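\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{idea}{Idea of the proof}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\mult}{mult}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\td{\widetilde}
\def\wh{\widehat}

\begin{document}

\title{Ribbon concordances to cable knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10; 57K32; 20F70}
\keywords{Ribbon concordance; Cable knot; Unitary representation}

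\begin{abstract}
We show that if a non-trivial knot admits a ribbon concordance to a
$(p,q)$-cable, then it is itself a $(p,q)$-cable. This proves a conjecture of
Hom and Park, together with their conjectured lower bound on the genus of such
a knot. In particular, no hyperbolic or composite knot is ribbon concordant to
a cable.

We use the fixed point index to construct a left inverse for the map that the
concordance induces on the cohomology of spaces of unitary representations.
This left inverse respects direct sums and deformations. Bending in finite
covers then shows that a primitive peripheral element can have a proper root
in the group of the concordance only if it is a cabling slope.
\end{abstract}

\maketitle

\section{Introduction}

Ribbon concordance was introduced by Gordon~\cite{Gordon}, and
Agol~\cite{Agol} proved that it partially orders the knots in~$S^3$. We use
the following convention for its direction.

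\begin{defn}
A smooth concordance $F \subset S^3 \times I$ from $J \subset S^3 \times
\{0\}$ to $K \subset S^3 \times \{1\}$ is \emph{ribbon} if the projection
$F \to I$ is a Morse function without critical points of index two. If there
is such a concordance, we write $J \le K$, and call $J$ a \emph{predecessor}
of~$K$.
\end{defn}

Juh\'asz and Marengon~\cite{JM} showed that the maps induced by concordances
on knot Floer homology preserve both gradings. As these maps are functorial, a
concordance with a left inverse induces an injection in each grading.
Zemke~\cite{Zemke} discovered that the map of a ribbon concordance has a left
inverse too, even when the concordance has none. Consequently, $J \le K$
implies that $g(J) \le g(K)$, where $g$ is the Seifert genus.

Less is known about which geometric features of a knot pass to its
predecessors. For coprime integers $p \ge 2$ and~$q$, let $K_{p,q}$ be the
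$(p,q)$-cable of~$K$, where $p$ is the longitudinal winding number. If $K$ is
the unknot, this is the torus knot~$T_{p,q}$. Hom and
Park~\cite[Conjecture~1.1]{HP} conjectured that all non-trivial predecessors
of a $(p,q)$-cable are $(p,q)$-cables. Our main result confirms this.

\begin{thm} \label{thm:main}
Let $K$ be a knot in $S^3$, and let $p \ge 2$ and $q$ be coprime integers. If
$J$ is a non-trivial knot and $J \le K_{p,q}$, then $J = L_{p,q}$ for some
knot~$L$.
\end{thm}

The unknot has to be excluded, as $K_{p,1}$ is ribbon whenever $K$ is. Using
the concordance maps on knot Floer homology, Hom and Park~\cite{HP} proved
Theorem~\ref{thm:main} when $J$ is a cable of the same knot~$K$, a torus knot,
or a knot of genus one, and also for certain cables of slice knots of
simplicial volume zero. When $K$ is fibred, they showed that $J$ is prime. In
the fibred case, one can also study predecessors by compressing the monodromy;
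see Agol and Ren~\cite{AR}. We make no assumption on $K$, and none on $J$
beyond non-triviality.

The second part of the following corollary is \cite[Conjecture~1.8]{HP}.

\begin{cor} \label{cor:main}
Suppose that $J$ is non-trivial and $J \le K_{p,q}$. Then
\begin{enumerate}
\item $J$ is prime and is not hyperbolic,
\item either $J = T_{p,q}$, or $J$ is not a torus knot and
$g(J) \ge p + g(T_{p,q})$, and
\item $g(J) = pn + g(T_{p,q})$ for an integer $0 \le n \le g(K)$.
\end{enumerate}
\end{cor}

To motivate the proof, first consider an invertible concordance from $J$ to
$K_{p,q}$, as in~\cite{JM}. Let $G$ be the fundamental group of its exterior,
and let $\G_J$ be the group of~$J$, with meridian $\mu$ and
longitude~$\lambda$. The element $f = \mu^{pq}\lambda$ has a $p$-th root in
the group of the cable, and hence in~$G$. The left inverse gives a retraction
$G \to \G_J$, so $f$ has a $p$-th root in~$\G_J$. It is classical that this
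forces $J$ to be a cable or a torus knot; see Simon~\cite{Simon}.

For a ribbon concordance, no retraction is available. What we know is that
$G$ is a \emph{unimodular extension} of~$\G_J$: it is obtained by adding
equally many generators and relations, and the matrix of exponent sums is
invertible over~$\Z$. We show that this suffices.

\begin{thm} \label{thm:roots}
Let $J$ be a non-trivial knot, let $f$ be a primitive element of its
peripheral subgroup, and let $p \ge 2$. Suppose that $f$ becomes a $p$-th
power in a unimodular extension of~$\G_J$. Then $J = L_{a,b}$ and
$f^{\pm 1} = \mu^{ab}\lambda$ for some knot $L$ and coprime integers
$a \ge 2$ and~$b$. If $L$ is non-trivial, then $p$ divides~$a$.
\end{thm}

Our argument formally resembles those of \cite{JM} and~\cite{Zemke}: we apply a functor, find a
left inverse, and show that it respects a grading. However, we replace knot
Floer homology by the cohomology of spaces of unitary representations, and the
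Alexander grading by the eigenvalues of~$f$. The left inverse is given by the
fixed point index. It allows us to count how many eigenvalues of the root lie
over each eigenvalue of $f$, in a way that depends only on a representation
of~$\G_J$. We then carry a simple eigenvalue of $f$ once around the circle,
which permutes its $p$-th roots cyclically, and contradicts the integrality of
this count.

The degree argument underlying our count is due to Gerstenhaber and
Rothaus~\cite{GR}. It was applied to ribbon concordances by
Gordon~\cite{Gordon}, and representation spaces are also central to the work
of Daemi, Lidman, Vela-Vick, and Wong~\cite{DLVW} and of Agol~\cite{Agol}.
Our methods do not produce a concordance between the companions, so we are
left with the following.

\begin{qn}
Does $L_{p,q} \le K_{p,q}$ imply that $L \le K$?
\end{qn}

Section~\ref{sec:review} collects the facts that we need about concordances
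and 3-manifolds. In Section~\ref{sec:count}, we construct the count of roots
(Proposition~\ref{prop:count}). In Section~\ref{sec:bending}, we show that
certain configurations in finite covers obstruct such a count
(Proposition~\ref{prop:divisible}), and in Section~\ref{sec:covers} we find
these configurations (Theorem~\ref{thm:data}). The results stated above are
deduced in Section~\ref{sec:proofs}.

\section{Ribbon concordances and knot exteriors} \label{sec:review}

In this section, we fix notation and state the results that we quote. All
covering spaces are connected.

\subsection{The group of a ribbon concordance}

\begin{defn}
A \emph{unimodular extension} of a group $\G$ is a group of the form
\[
G = \bigl(\G * \langle x_1,\dots,x_n \rangle\bigr) /
\langle\!\langle r_1,\dots,r_n \rangle\!\rangle,
\]
together with the natural map $\G \to G$, such that the matrix of exponent
sums of the $x_j$ in the $r_i$ has determinant~$\pm 1$.
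\end{defn}

Note that $H_1(\G) \to H_1(G)$ is then an isomorphism. We write $E(J)$ for the
exterior of the knot~$J$, so $\G_J = \pi_1(E(J))$. The following is contained
in the proof of \cite[Lemma~3.1]{Gordon}.

\begin{lem} \label{lem:ribbon}
If $W$ is the exterior of a ribbon concordance from $J$ to~$K$, then
$\pi_1(W)$ is a unimodular extension of~$\G_J$. The meridian and the longitude
of $J$ agree with those of $K$ in~$\pi_1(W)$.
\end{lem}

\begin{proof}
We obtain $W$ from $E(J) \times I$ by attaching a 1-handle for each minimum
and a 2-handle for each saddle. The matrix of exponent sums is the boundary
map of the cellular chain complex of $(W,E(J))$, and $H_*(W,E(J)) = 0$. The
boundary of a neighbourhood of the concordance identifies the two peripheral
subgroups. This matches the meridians, and also the longitudes, since these
generate the kernels of the maps to~$H_1(W)$.
\end{proof}

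\subsection{The outer piece of a knot exterior} \label{sec:jsj}

Cutting $E(L_{a,b})$ along the cabling annulus gives $E(L)$ and a solid torus.
Hence
\begin{equation} \label{eqn:cable}
\G_{L_{a,b}} = \bigl\langle\, \G_L,\, x \mid x^a = \mu_L^b \lambda_L^a
\,\bigr\rangle,
\end{equation}
and $x^a$, which is the core of the annulus, is conjugate to the peripheral
element $\mu^{ab}\lambda$ of the cable.

Let $J$ be a non-trivial knot, and write $E = E(J)$. The \emph{outer piece}
$M$ of $E$ is the JSJ piece containing~$\partial E$. We call
$\partial M \setminus \partial E$ the \emph{inner boundary} of~$M$, and use
the same name for its preimage in a cover of~$M$. One of the following holds;
see~\cite{Budney}.
\begin{itemize}
\item The interior of $M$ is hyperbolic of finite volume.
\item $J = L_{a,b}$ with $a \ge 2$, where $L$ might be trivial, and $M$ is
Seifert fibred with regular fibre $\mu^{ab}\lambda$.
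\item $J$ is composite, and $M$ is Seifert fibred with regular fibre~$\mu$.
\end{itemize}
In the last two cases, the base orbifold is orientable and has negative Euler
characteristic. We say that a primitive element $f \in \pi_1(\partial E)$ is a
\emph{fibre} if $M$ is Seifert fibred and $f^{\pm 1}$ is the regular fibre.

\begin{thm} \label{thm:knotgroup}
Let $J$, $E$, and $M$ be as above.
\begin{enumerate}
\item \label{it:efficient} If $P$ has finite index in $\pi_1(M)$, there is a
finite index normal subgroup $\G_0$ of $\G_J$ such that
$\G_0 \cap \pi_1(M) \subseteq P$. In particular,
$P\G_0 \cap \pi_1(M) = P$.
\item \label{it:retract} The group $\pi_1(\partial E)$ is a retract of a
finite index subgroup of~$\G_J$.
\end{enumerate}
\end{thm}

Part~\eqref{it:efficient} follows from the efficiency of the JSJ
decomposition, proved by Wilton and Zalesskii~\cite[Theorem~A]{WZ}; see
\cite[Section~2]{Wilkes} for manifolds with boundary. Knot groups are
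virtually special by the work of Agol, Liu, Przytycki, and Wise (see \cite{PW}
and~\cite{AFW}), so part~\eqref{it:retract} follows from the work of
Minasyan~\cite[Proposition~1.5 and Corollary~1.6]{Minasyan}.

\subsection{Kleinian groups}

\begin{thm} \label{thm:kleinian}
Let $\Lambda$ be a torsion-free lattice in $\mathrm{PSL}_2(\C)$.
\begin{enumerate}
\item \label{it:product} A product of finitely many finitely generated
subgroups of $\Lambda$ is closed in the profinite topology.
\item \label{it:QF} Any two points of $\partial \HH^3$ are separated by the
limit circle of a quasi-Fuchsian closed surface subgroup of~$\Lambda$.
\item \label{it:tame} A finitely generated subgroup of $\Lambda$ is either
geometrically finite, or has a finite index subgroup that is the fibre group
of a fibration of a finite cover of $\HH^3/\Lambda$ over the circle.
\end{enumerate}
\end{thm}

Part~\eqref{it:product} is due to Minasyan and Mineh~\cite[Theorem~2.2]{MM}.
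Part~\eqref{it:QF} follows from \cite[Theorem~1.1]{CF}, which is due to Kahn
and Markovic~\cite{KM} in the closed case and to Cooper and Futer in general.
Part~\eqref{it:tame} combines the tameness theorem of Agol and Calegari--Gabai
with Canary's covering theorem; see \cite[Section~4.1]{AFW}.

If $H \le \Lambda$ is geometrically finite, there is a non-empty $H$-invariant
closed convex set in $\HH^3$ all of whose metric neighbourhoods have finite
volume modulo~$H$; see~\cite{Bowditch}. When $H$ is elementary, one can take a
point, an axis, a horoball, or the intersection of a horoball with a plane.

\section{A left inverse on spaces of representations} \label{sec:count}

All representations will be unitary and finite dimensional. We write
$\mult(\eta,D)$ for the multiplicity of $\eta$ as an eigenvalue of the
matrix~$D$. If $f = z^p$ in a group~$\G$, then the function
$\mult(\zeta,\rho(z))$ has the following properties with $\kappa = 1$.

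\begin{defn}
Let $\G$ be a finitely generated group, $f \in \G$, and $p \ge 2$. A
\emph{root count} for $(\G,f,p)$ of \emph{weight} $\kappa \in \Z$ assigns an
integer $m(\rho,\zeta)$ to every representation $\rho$ of $\G$ and every
$\zeta \in S^1$, subject to the following conditions.
\begin{enumerate}[(R1)]
\item If $\zeta^p$ is not an eigenvalue of $\rho(f)$, then
$m(\rho,\zeta) = 0$. For every $\eta \in S^1$,
\[
\sum_{\zeta^p = \eta} m(\rho,\zeta) = \kappa \cdot \mult(\eta,\rho(f)).
\]
\item The number $m(\rho,\zeta)$ depends only on the equivalence class
of~$\rho$, and $m(\rho \oplus \rho',\zeta) = m(\rho,\zeta) + m(\rho',\zeta)$.
\item If $(\rho_t,\zeta_t)$ is a continuous path along which
$\mult(\zeta_t^p,\rho_t(f))$ is constant, then $m(\rho_t,\zeta_t)$ is
constant.
\end{enumerate}
\end{defn}

The aim of this section is to prove that a root in a unimodular extension is
enough to obtain such a function.

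\begin{prop} \label{prop:count}
If $f \in \G$ becomes a $p$-th power in a unimodular extension of~$\G$, then
$(\G,f,p)$ has a root count of weight one.
\end{prop}

\subsection{The fixed point index}

Let $\Psi$ be a self-map of a closed manifold, and let $X$ be an open and
closed subset of $\Fix(\Psi)$. The fixed point index $\ind(\Psi,X) \in \Z$ is
additive in~$X$, multiplicative under products, and invariant under homotopies
during which the relevant part of the fixed set stays isolated from the rest.
The index of all of $\Fix(\Psi)$ is the Lefschetz number. If $\Psi$ maps a
neighbourhood of $X$ into a closed submanifold, the index can be computed in
that submanifold. For these facts, see \cite[Sections~VII.5 and~VII.6]{Dold}.
The next lemma is a standard localization principle.

\begin{lem} \label{lem:circle}
Suppose that $S^1$ acts smoothly on a closed manifold~$Y$, and freely outside
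its fixed submanifold~$Y_0$. If $\Psi \colon Y \to Y$ is smooth and
equivariant, and $X$ is an invariant open and closed subset of $\Fix(\Psi)$,
then
\[
\ind(\Psi,X) = \ind(\Psi|_{Y_0}, X \cap Y_0).
\]
\end{lem}

\begin{proof}
Choose an invariant open set $U \supseteq X$ whose closure contains no other
fixed points of~$\Psi$. Let $c \colon Y \to Y$ be a smooth equivariant map,
$C^0$-close to the identity, that agrees with the projection to $Y_0$ on a
thin tubular neighbourhood of~$Y_0$. Replacing $\Psi$ by $\Psi \circ c$
changes neither the total index in $U$ nor the restriction to~$Y_0$. The new
map sends a neighbourhood of $Y_0$ into~$Y_0$. So its fixed points in
$U \cap Y_0$ are isolated from the others, and contribute
$\ind(\Psi|_{Y_0}, X \cap Y_0)$.

The other fixed points in $U$ form a compact invariant subset of
$Y \setminus Y_0$. For each prime~$r$, the group $\Z/r \subset S^1$ acts
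freely there, so a small $\Z/r$-equivariant perturbation makes them
non-degenerate. They then come in orbits of $r$ points of equal index. Their
contribution is divisible by every prime, and hence vanishes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}

Let $G$ be the extension, and suppose that $z^p = f$ in~$G$. By multiplying,
inverting, and permuting the relators, we can make the matrix of exponent sums
the identity. The relations then read $x_i = w_i$, where every $x_j$ has
exponent sum zero in every~$w_i$. Given $\rho \colon \G \to U(d)$, evaluating
the words $w_1,\dots,w_n$ defines a smooth map
\[
\Psi_\rho \colon U(d)^n \to U(d)^n.
\]
Its fixed points $x$ correspond to the extensions $\rho_x$ of $\rho$ to~$G$.

The ring $H^*(U(d);\Q)$ is generated by primitive classes. The pull-back of a
primitive class is additive under the pointwise product of maps to~$U(d)$, and
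is zero for constant maps. As the exponent sums vanish, $\Psi_\rho$ induces
zero on rational cohomology in positive degrees. Therefore
\begin{equation} \label{eqn:one}
\ind(\Psi_\rho,\Fix(\Psi_\rho)) = 1.
\end{equation}
For a locally constant function $u \colon \Fix(\Psi_\rho) \to \Z$, let
\[
I_\rho(u) = \sum_{k \in \Z} k \cdot \ind(\Psi_\rho, u^{-1}(k)).
\]
This is additive in~$u$. By Equation~\eqref{eqn:one}, it is a left inverse of
the map $H^0(\{\rho\}) \to H^0(\Fix(\Psi_\rho))$ induced by restricting
representations from $G$ to~$\G$.

The eigenvalues of $\rho_x(z)$ lie in a finite set independent of~$x$, namely
the set of $p$-th roots of the eigenvalues of~$\rho(f)$. So their
multiplicities are locally constant in~$x$, and we can define
\[
m(\rho,\zeta) = I_\rho\bigl(x \mapsto \mult(\zeta,\rho_x(z))\bigr).
\]
Condition (R1) holds for each $\rho_x$, and hence for~$m$.

Conjugating $\rho$ conjugates $\Psi_\rho$ by a diffeomorphism, and leaves $m$
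unchanged. Now let $\rho$ and $\rho'$ have dimensions $d$ and~$d'$. The circle
of matrices $e^{i\theta} I_d \oplus I_{d'}$ acts on $U(d+d')^n$ by
conjugation. This action commutes with $\Psi_{\rho \oplus \rho'}$ and
preserves the spectrum of~$z$. It is free outside its fixed submanifold
$U(d)^n \times U(d')^n$, on which $\Psi_{\rho \oplus \rho'}$ restricts to
$\Psi_\rho \times \Psi_{\rho'}$. By Lemma~\ref{lem:circle} and the
multiplicativity of the index,
\[
m(\rho \oplus \rho',\zeta) = m(\rho,\zeta)\, I_{\rho'}(1) +
I_\rho(1)\, m(\rho',\zeta).
\]
Together with Equation~\eqref{eqn:one}, this gives (R2).

In the situation of (R3), the $\zeta_t^p$-eigenspace of $\rho_t(f)$ varies
continuously with~$t$. For $x \in \Fix(\Psi_{\rho_t})$, the matrix
$\zeta_t^{-1}(\rho_t)_x(z)$ acts on this eigenspace with order dividing~$p$.
The multiplicity of $\zeta_t$ in $(\rho_t)_x(z)$ is the average of the traces
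of the first $p$ powers of this action. So it is continuous, and hence locally
constant, on the compact set of pairs $(t,x)$ with
$x \in \Fix(\Psi_{\rho_t})$. Now (R3) follows from the homotopy invariance of
the index. \qed

\subsection{Passing to the companion}

Weights other than one arise as follows.

\begin{lem} \label{lem:companion}
Let $f = \mu_L^b\lambda_L^a$. If $(\G_{L_{a,b}},f,p)$ has a root count of
weight one, then $(\G_L,f,p)$ has a root count of weight~$a$.
\end{lem}

\begin{proof}
Given a representation $\rho$ of $\G_L$ on~$V$, let $\G_L$ act diagonally
on~$V^a$, and let
\[
x \cdot (v_1,\dots,v_a) = (\rho(f)v_a, v_1,\dots,v_{a-1}).
\]
By Equation~\eqref{eqn:cable}, this defines a representation $\rho^+$ of
$\G_{L_{a,b}}$, and $\rho^+(f) = \rho(f)^{\oplus a}$. The assignment
$\rho \mapsto \rho^+$ is continuous, and respects equivalence and direct sums.
So $m(\rho^+,\zeta)$ is a root count of weight~$a$.
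\end{proof}

\section{Bending and the weight of a root count} \label{sec:bending}

\subsection{Bending data}

Let $E$ be a knot exterior with group~$\G$, and let $f$ be an oriented
essential simple closed curve in~$\partial E$. An \emph{elevation} of a simple
closed curve to a finite cover is a component of its preimage.

\begin{defn}
Let $c$ be a simple closed curve in a compact connected manifold~$X$, and let
$Y_1,\dots,Y_k$ be subcomplexes of~$X$. We say that $c$ is \emph{virtually
independent} of $Y_1,\dots,Y_k$ if there is a finite cover $\wh X \to X$ and a
class $\psi \in H^1(\wh X;\Z)$ that restricts to zero on the preimage of
each~$Y_i$, and is non-zero on some elevation of~$c$.
\end{defn}

\begin{defn} \label{defn:data}
\emph{Bending data} for $(E,f)$ consist of
\begin{itemize}
\item a finite cover $E' \to E$, in which the elevations of $f$ are
$f_1,\dots,f_r$, of degrees $n_1,\dots,n_r$,
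\item a class $\alpha \in H^1(E';\Z)$ such that $\alpha(f_1) = n_1$, and
\item a connected, co-oriented, properly embedded surface $S \subset E'$ whose
boundary crosses $f_1$ in $\nu \ge 1$ points, always positively,
\end{itemize}
such that one of the following holds:
\begin{enumerate}[(A)]
\item $\nu = 1$, and for every $j \ge 2$, the curve $f_j$ is virtually
independent of the pair of subcomplexes $S$, $f_1$.
\item For every $j \ge 2$, the curve $f_j$ is virtually independent of
$S \cup f_1$.
\end{enumerate}
\end{defn}

\begin{prop} \label{prop:divisible}
If $(E,f)$ admits bending data, then the weight of every root count for
$(\G,f,p)$ is divisible by~$p$.
\end{prop}

\begin{idea}
We twist a representation of $\pi_1(E')$ by $e^{i\theta\alpha}$ and induce it
to~$\G$. As $\theta$ runs from $0$ to~$2\pi$, an eigenvalue of $f$ coming from
$f_1$ travels once around the circle. If it stayed simple, (R3) would give the
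same count at each of its $p$-th roots. However, it can collide with
eigenvalues coming from the other~$f_j$. Virtual independence provides, for
each~$\theta$, a representation for which there is no collision at that
moment. Bending along $S$ lets us move the simple eigenvalue from one such
representation to another inside their direct sum, and then (R2) lets us
discard the old summand.
\end{idea}

The next two subsections carry out this plan. We write $\G' = \pi_1(E')$, with
basepoint in $S \cap f_1$. Let $H \le \G'$ be the image of $\pi_1(S)$ in
case~(A), and that of $\pi_1(S \cup f_1)$ in case~(B). If $\sigma$ is a
representation of~$\G'$, then decomposing $\G/\G'$ into orbits of $f$ shows
that
\begin{equation} \label{eqn:induced}
\mult\bigl(\eta, (\Ind_{\G'}^{\G}\sigma)(f)\bigr) =
\sum_{j=1}^r \mult(\eta^{n_j},\sigma(f_j)).
\end{equation}

\subsection{Admissible pairs}

\begin{defn}
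Let $\sigma$ be a representation of~$\G'$, let $v$ be a unit vector, and let
$\theta \in \R$. The pair $(\sigma,v)$ is \emph{$\theta$-admissible} if
\begin{enumerate}
\item \label{it:fixed} $v$ is fixed by $\sigma(H)$,
\item \label{it:proj} $v$ is not orthogonal to $\ker(\sigma(f_1)-1)$, and
\item \label{it:avoid} $e^{i\theta(n_j - \alpha(f_j))}$ is not an eigenvalue
of $\sigma(f_j)$ for any $j \ge 2$.
\end{enumerate}
\end{defn}

For a fixed pair, this condition on $\theta$ is open and $2\pi$-periodic.

\begin{lem} \label{lem:admissible}
For every $\theta \in \R$, there is a $\theta$-admissible pair.
\end{lem}

\begin{proof}
Choose a finite regular cover $E'' \to E'$ that factors through the covers
witnessing the virtual independence of $f_2,\dots,f_r$, and let
$\G'' = \pi_1(E'')$. Let $U \le H^1(E'';\Z)$ consist of the classes that
vanish on the preimages of $S$ and of $f_1$ in case~(A), and on the preimage
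of $S \cup f_1$ in case~(B). The deck group preserves~$U$, and is transitive
on the elevations of each~$f_j$. Hence, for $j \ge 2$, every elevation of
$f_j$ defines a non-zero functional on~$U$. As there are finitely many of
these, some $\psi \in U$ is non-zero on all of them.

For $s \in \R$, consider the representation
\[
\sigma_s = \Ind_{\G''}^{\G'} e^{is\psi} = \C[\G'] \otimes_{\C[\G'']} \C.
\]
If $\eta$ is an eigenvalue of $\sigma_s(f_j)$, then $\eta^k = e^{is\psi(c)}$
for some elevation $c$ of $f_j$ to~$E''$, where $k$ is the degree of $c$
over~$f_j$. Since $\psi(c) \neq 0$ for $j \ge 2$, condition~\eqref{it:avoid}
holds for all $s$ outside a discrete set.

If $B$ is either $H$ or $\langle f_1 \rangle$, then $\psi$ vanishes on
$B \cap \G''$. So the vector
\[
u_s(B) = \sum_{h \in B/(B \cap \G'')} h \otimes 1
\]
is well-defined, non-zero, and fixed by~$B$. The inner product of $u_s(H)$ and
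$u_s(\langle f_1 \rangle)$ is a non-empty finite sum of terms $e^{iks}$ with
$k \in \Z$, so it too is non-zero outside a discrete set. For $s$ outside both
sets, $\sigma_s$ and the normalization of $u_s(H)$ form a $\theta$-admissible
pair.
\end{proof}

We now deform an admissible pair $(\sigma,v)$ using the bending construction
of Thurston and of Johnson and Millson~\cite{JMi}. View $\sigma$ as a flat
Hermitian bundle on~$E'$. The vector $v$ extends to a parallel section
over~$S$; let $P$ be the orthogonal projection onto its span. Cutting the
bundle along $S$ and regluing by $\exp(i\e P)$ gives a representation
$\sigma^{v,\e}$. It depends continuously on $v$ and~$\e$, and
$\sigma^{v,0} = \sigma$. Up to conjugation,
\begin{equation} \label{eqn:bend}
\sigma^{v,\e}(f_1) = \exp(i\nu\e P)\,\sigma(f_1),
\end{equation}
where $P$ is taken at the basepoint. In case~(A), this is because $f_1$
crosses $S$ once. In case~(B), the section extends to a parallel section over
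$S \cup f_1$, so $P$ commutes with parallel transport along~$f_1$, and the
$\nu$ factors can be collected.

\begin{lem} \label{lem:simple}
For small $\e > 0$, the matrix $\sigma^{v,\e}(f_1)$ has exactly one eigenvalue
$e^{i\beta}$ that is close to $1$ but different from~$1$, and this eigenvalue
is simple. The number $\beta$ depends continuously on $(v,\e)$ and tends to
zero with~$\e$. For fixed~$\sigma$, all this holds uniformly in~$v$.
\end{lem}

\begin{proof}
Let $D = \sigma(f_1)$ and $V_1 = \ker(D-1)$. Fix a closed arc about $1$ that
contains no other eigenvalue of~$D$. For $\e$ small, independently of~$v$, the
matrix in Equation~\eqref{eqn:bend} has exactly $\dim V_1$ eigenvalues in this
arc, counted with multiplicity, and these tend to $1$ with~$\e$. A vector $y$
is fixed by this matrix if and only if
\[
(D-1)y = (e^{-i\nu\e}-1)\langle y,v \rangle\, v.
\]
The left-hand side is orthogonal to~$V_1$, while $v$ is not. So the fixed
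space is $V_1 \cap v^\perp$, which has dimension $\dim V_1 - 1$. This leaves
exactly one further eigenvalue in the arc, and it varies continuously.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:divisible}}

Let $m$ be a root count of weight~$\kappa$. Given a $\theta$-admissible pair
$(\sigma,v)$ and a small $\e > 0$, let $\beta$ be as in
Lemma~\ref{lem:simple}, and set
\[
\rho = \Ind_{\G'}^{\G}\bigl(e^{i\theta\alpha} \otimes \sigma^{v,\e}\bigr),
\qquad \eta = e^{i(\theta + \beta/n_1)}.
\]
Then $\eta$ is a simple eigenvalue of~$\rho(f)$. Indeed, as
$\alpha(f_1) = n_1$, the term $j = 1$ in Equation~\eqref{eqn:induced} is
$\mult(e^{i\beta},\sigma^{v,\e}(f_1)) = 1$. The other terms vanish for small
$\e$ by condition~\eqref{it:avoid}. The bound on $\e$ can be chosen uniformly
in~$v$, and locally uniformly in~$\theta$. For $l \in \Z/p$, we define
\[
w_l(\theta;\sigma,v) =
m\bigl(\rho,\, e^{i(\theta + \beta/n_1 + 2\pi l)/p}\bigr).
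\]
By (R3), this integer is independent of the small number $\e > 0$, and is
locally constant in~$\theta$. By (R1), the sum over $l \in \Z/p$ is~$\kappa$.

We claim that it is also independent of the pair. Let $(\sigma_0,v_0)$ and
$(\sigma_1,v_1)$ be $\theta$-admissible. Put
$\sigma = \sigma_0 \oplus \sigma_1$ and
\[
v(t) = (\cos t \cdot v_0,\, \sin t \cdot v_1), \qquad 0 \le t \le \pi/2.
\]
Each pair $(\sigma,v(t))$ is $\theta$-admissible, and we can use the same $\e$
for all~$t$. As $\eta$ stays simple, $w_l(\theta;\sigma,v(t))$ is independent
of $t$ by (R3). For $t = 0$, we have
$\sigma^{v(0),\e} = \sigma_0^{v_0,\e} \oplus \sigma_1$, and $\rho$ splits
accordingly. The number $\beta$ is the one associated with $(\sigma_0,v_0)$.
So the simple eigenvalue $\eta$ occurs in the first summand of~$\rho$, and not
in the second. By (R1) and (R2),
\[
w_l(\theta;\sigma,v(0)) = w_l(\theta;\sigma_0,v_0).
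\]
In the same way, $w_l(\theta;\sigma,v(\pi/2)) = w_l(\theta;\sigma_1,v_1)$,
which proves the claim.

Using Lemma~\ref{lem:admissible}, we obtain functions $w_l \colon \R \to \Z$
that are locally constant, and hence constant. Since $\alpha$ is integral,
replacing $\theta$ by $\theta + 2\pi$ does not change~$\rho$, so
\[
w_l(\theta + 2\pi) = w_{l+1}(\theta).
\]
Thus all the $w_l$ are equal, and $\kappa = p\,w_0$. \qed

\section{Bending data for knot exteriors} \label{sec:covers}

This section is devoted to the following result.

\begin{thm} \label{thm:data}
Let $E$ be the exterior of a non-trivial knot, and let
$f \in \pi_1(\partial E)$ be primitive. If $f$ is not a fibre, then $(E,f)$
admits bending data.
\end{thm}

The constructions take place over the outer piece~$M$. The next lemma extends
them to covers of~$E$.

\begin{lem} \label{lem:extend}
Let $E' \to E$ be a finite cover, $M'$ a component of the preimage of~$M$, and
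$c$ a simple closed curve in~$M'$. Let $Y_1,\dots,Y_k$ be subcomplexes
of~$E'$, each contained in $M'$ or disjoint from it. Suppose that, in~$M'$,
the curve $c$ is virtually independent of the collection formed by the inner
boundary and those $Y_i$ that lie in~$M'$. Then $c$ is virtually independent
of $Y_1,\dots,Y_k$ in~$E'$.
\end{lem}

\begin{proof}
Let $\wh M \to M'$ and $\psi$ be given by the hypothesis. Apply
Theorem~\ref{thm:knotgroup}\eqref{it:efficient} to the normal core of
$\pi_1(\wh M)$ in~$\pi_1(M)$, and intersect the resulting subgroup with the
normal core of~$\pi_1(E')$. This gives a finite cover $\wh E \to E'$ such that
any component $M''$ of the preimage of $M'$ covers $M'$ via~$\wh M$. Pull
$\psi$ back to one such component. The frontier of $M''$ in $\wh E$ is its
inner boundary, where this class vanishes. By the Mayer--Vietoris sequence, it
extends to a class on $\wh E$ that is zero on the closure of
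$\wh E \setminus M''$. Each component of the preimage of $Y_i$ lies either in
$M''$ or in its complement, so the extension has the required properties.
\end{proof}

\subsection{Seifert fibred outer pieces}

Suppose that $M$ is Seifert fibred. Let $M_0$ be any finite cover of~$M$, and
let $T$ be a boundary torus of $M_0$ over~$\partial E$. The base orbifold of
$M_0$ is orientable, with non-empty boundary and negative Euler
characteristic. Its group is virtually free, and the subgroup carried by the
boundary circle under $T$ is proper and separable. Hence there is a finite
orbifold cover of degree at least two in which this circle has an elevation of
degree one, and therefore also a second elevation. Join these two by an
embedded arc that avoids the cone points. Pulling back the Seifert fibration,
we obtain the following:
\begin{itemize}
\item[$(*)$] There is a finite cover $M_1 \to M_0$ with distinct boundary tori
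$T_1$ and $T_2$ over~$T$ such that $T_1 \to T$ is a homeomorphism, and there
is a two-sided vertical annulus connecting $T_1$ and~$T_2$.
\end{itemize}
The class dual to the annulus vanishes on all the other boundary tori. As $f$
is not a fibre, it is non-zero on each elevation of $f$ in~$T_1$.
Consequently:
\begin{itemize}
\item[$(**)$] In any finite cover of~$M$, every elevation of $f$ is virtually
independent of the union of the boundary tori that do not contain it.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:data} when $M$ is Seifert fibred]
By Theorem~\ref{thm:knotgroup}\eqref{it:retract}, and as $f$ is primitive,
there is a finite cover $E_0 \to E$ with a boundary torus $T$ of degree one,
and a class in $H^1(E_0;\Z)$ that takes the value $1$ on the lift of $f$
to~$T$. Let $M_0$ be the component of the preimage of $M$ that contains~$T$.
Apply $(*)$ to get $M_1$, $T_1$, and an annulus~$S$. By
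Theorem~\ref{thm:knotgroup}\eqref{it:efficient}, some finite index subgroup of
$\pi_1(E)$ meets $\pi_1(M)$ in~$\pi_1(M_1)$. Its intersection with
$\pi_1(E_0)$ defines a cover $E' \to E_0$ that contains~$M_1$. Let $\alpha$ be
the pull-back of the above class.

The torus $T_1$ contains a single elevation $f_1$ of~$f$, and
$n_1 = \alpha(f_1) = 1$. We can take $f$ transverse to the fibres, so $S$
crosses $f_1$ coherently and at least once. It remains to check
condition~(B). Let $j \ge 2$. If $f_j \subset M_1$, then by $(**)$ it is
virtually independent in $M_1$ of $T_1$ and the inner boundary. As
$S \cup T_1$ deformation retracts onto~$T_1$, a class that vanishes on the
preimage of $T_1$ also vanishes on that of $S \cup f_1$. So
Lemma~\ref{lem:extend} applies. If $f_j$ lies in another component of the
preimage of~$M$, this component is disjoint from $S \cup f_1$, and we again
use $(**)$ and Lemma~\ref{lem:extend}.
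\end{proof}

\subsection{Virtual independence in hyperbolic manifolds}

The following lemma replaces $(**)$ in the hyperbolic case. It is close in
spirit to the results of Haglund and Wise~\cite{HW} on trivial wall
projections. We derive it directly from Theorem~\ref{thm:kleinian}.

\begin{lem} \label{lem:independent}
Let $\Lambda$ be a torsion-free lattice in $\mathrm{PSL}_2(\C)$, and let
$g \in \Lambda$ be loxodromic. Let $H_1,\dots,H_k$ be finitely generated,
geometrically finite subgroups, none of which contains a conjugate of a
non-trivial power of~$g$. Then there is a finite index subgroup
$\wh\Lambda \le \Lambda$ and a homomorphism
$\psi \colon \wh\Lambda \to \Z$ that is non-zero on a power of~$g$, and
vanishes on $\wh\Lambda \cap xH_ix^{-1}$ for all $x \in \Lambda$ and all~$i$.
\end{lem}

\begin{proof}
Let $\ell \cong \R$ be the axis of~$g$, oriented in the direction of
translation. Let $\xi \colon \HH^3 \to \ell$ be the nearest point projection,
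and fix $o \in \ell$. Let $Y_i$ be the union of $H_i o$ and the
$H_i$-translates of the segments $[o,ho]$, where $h$ runs over a finite
generating set of~$H_i$. It is connected, and compact modulo~$H_i$.

First, we show that the sets $\xi(xY_i)$, for $x \in \Lambda$, have diameter
bounded by a constant~$R$. There is an $H_i$-invariant convex set
$C \supseteq Y_i$ whose metric neighbourhoods have finite volume modulo~$H_i$.
The points of $\Lambda o$ are uniformly separated and have trivial
stabilizers, so those within distance $1$ of $C$ fall into finitely many
$H_i$-orbits. If $\xi(xY_i)$ has large diameter, then $xC$ contains a geodesic
that passes within distance $1$ of every point of a long segment of~$\ell$.
Then two points $x^{-1}g^lo$ and $x^{-1}g^{l'}o$ with $l \neq l'$ lie in the
same $H_i$-orbit. This gives $g^{l-l'} \in xH_ix^{-1}$, contrary to our
assumption.

By Theorem~\ref{thm:kleinian}\eqref{it:QF}, there is a quasi-Fuchsian closed
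surface subgroup $A \le \Lambda$ whose limit circle separates the endpoints
of~$\ell$. Let $\td A \subset \HH^3$ be the preimage of a level surface of the
product $\HH^3/A$, chosen transverse to~$\ell$. Then $\xi(\td A)$ is bounded,
and the plane $\td A$ meets $\ell$ in an odd number of points. Choose $e > 0$
such that, for $\td B = g^e\td A$,
\[
\inf \xi(\td B) > \sup \xi(\td A) + R,
\]
and write $B = g^eAg^{-e}$. No translate of any $Y_i$ meets both $\td A$
and~$\td B$.

Next, we pass to a finite cover in which this picture persists. Let $Z$ be the
set of $y \in \Lambda$ that satisfy at least one of the following:
\begin{enumerate}[(a)]
\item $y\td A$ meets $\td A$, and $y \notin A$;
\item $y\td B$ meets $\td A$, or a translate of some $Y_i$ meets both $\td A$
and~$y\td B$;
\item $y\td A$ meets~$\ell$, and $y \notin \langle g \rangle A$;
\item $y \in g^lA$ for some $0 < l < 2e$.
\end{enumerate}
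Then $1 \notin Z$. The sets $\td A$, $\td B$, $Y_i$, and $\ell$ are compact
modulo $A$, $B$, $H_i$, and $\langle g \rangle$, respectively. By proper
discontinuity, $Z$ is a finite union of sets of the form
\[
AxA, \quad AxB, \quad AxH_ix'B, \quad \langle g \rangle xA, \quad g^lA.
\]
Each of these is a translate of a product of finitely generated subgroups. By
Theorem~\ref{thm:kleinian}\eqref{it:product}, there is a finite index normal
subgroup $\Lambda'$ of $\Lambda$ disjoint from~$Z$.

By (a), (b), and normality, the $\Lambda'$-translates of $\td A$ and of
$\td B$ form two locally finite families of planes, all pairwise disjoint, and
no translate of any $Y_i$ meets both families. By (c) and~(d), the planes of
the first family that meet $\ell$ are the $g^{dl}\td A$ for $l \in \Z$, where
$d \ge 2e$ generates the subgroup $\{\, l : g^l \in \Lambda'A \,\}$ of~$\Z$.
The second family is the image of the first under~$g^e$, so its planes that
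meet $\ell$ are the $g^{e+dl}\td A$. Thus the two families alternate
along~$\ell$.

Choose a basepoint $o' \in \ell$ strictly between $\xi(g^{e-d}\td A)$
and~$\xi(\td A)$. Given $y \in \Lambda'$, follow a generic path from $o'$
to~$yo'$, writing $\mathsf a$ or $\mathsf b$ at each crossing with the first
or the second family, respectively. As $\HH^3$ is simply connected and the
planes are disjoint, this defines a homomorphism
\[
\chi \colon \Lambda' \to
\langle\, \mathsf a, \mathsf b \mid \mathsf a^2, \mathsf b^2 \,\rangle.
\]
If $n > 0$ and $g^n \in \Lambda'$, then $\chi(g^n) = (\mathsf{ab})^{n/d}$. An
element of $\Lambda' \cap xH_ix^{-1}$ preserves the connected set~$xY_i$,
which misses one of the families. So its image under $\chi$ is conjugate to
$1$, $\mathsf a$, or~$\mathsf b$, and has finite order. We let $\wh\Lambda$ be
the preimage of $\langle \mathsf{ab} \rangle \cong \Z$, and $\psi$ the
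restriction of~$\chi$.
\end{proof}

\subsection{Hyperbolic outer pieces}

Now suppose that $M$ is hyperbolic. If we Dehn fill $M$ along a slope
$\gamma \subset \partial E$ that meets $f$ once, then $f$ becomes isotopic to
the core $g$ of the solid torus. Let $N$ be the filled manifold, and let
$\Lambda = \pi_1(N)$. There are infinitely many such slopes. By Thurston's
Dehn surgery theorem~\cite{Thurston}, for all but finitely many of them, $N$
is hyperbolic and $g$ is a simple closed geodesic.

\begin{lem} \label{lem:Q}
We can choose $\gamma$ such that, in addition, $\Lambda$ has a geometrically
finite subgroup $Q$ that contains no conjugate of a non-trivial power of~$g$,
and is either a cusp subgroup $\Z^2$ or a quasi-Fuchsian closed surface group.
\end{lem}

\begin{proof}
If the inner boundary is non-empty, we take a cusp subgroup. Otherwise, $N$ is
closed. Let $Q \le \pi_1(M)$ be a quasi-Fuchsian closed surface subgroup, and
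let $C$ be the convex hull of its limit set. The image of $C$ in the interior
of $M$ is compact, and so misses a closed horoball neighbourhood of the cusp.
Choose $\gamma$ longer than $2\pi$ on the boundary of this neighbourhood. The
construction in the $2\pi$-theorem of Gromov and Thurston~\cite{BH} gives a
negatively curved metric on $N$ that is unchanged outside the neighbourhood,
and for which $g$ is a geodesic.

In this metric, every non-trivial element of $Q$ is represented by a closed
geodesic disjoint from~$g$. So it is neither trivial in $\Lambda$ nor
conjugate to a power of~$g$. The induced map from $C$ to the universal cover
of $N$ sends geodesics to geodesics, and hence is an isometric embedding.
Therefore $Q$ is undistorted in~$\Lambda$, and so is quasi-Fuchsian for the
hyperbolic metric on~$N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:data} when $M$ is hyperbolic]
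Apply Lemma~\ref{lem:independent} to $g$, with $Q$ and the cusp subgroups as
the~$H_i$. Let $\Lambda_1$ be the normal core of~$\wh\Lambda$, and let $N_1$
and $M_1$ be the corresponding covers of $N$ and~$M$. The classes in
$H^1(N_1;\Z)$ that vanish on every $\Lambda_1 \cap xH_ix^{-1}$ form a subgroup
invariant under the deck group, and one of them is non-zero on an elevation
of~$g$. As in the proof of Lemma~\ref{lem:admissible}, this subgroup contains
a class $\varphi$ that is non-zero on all elevations of~$g$. We can assume
that $\varphi$ is primitive. On~$M_1$, it vanishes on the inner boundary and
is non-zero on all elevations of~$f$. Pulling it back to a common cover, we
see the following:
\begin{itemize}
\item[$(\dagger)$] In any finite cover of~$M$, every elevation of $f$ is
virtually independent of the inner boundary.
\end{itemize}

Fix an elevation $f_0$ of $f$ to~$M_1$, and let $c = |\varphi(f_0)|$.
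Represent $\varphi$ by a smooth map $M_1 \to S^1$ that is constant on the
inner boundary and restricts to a covering map on~$f_0$. Let $M' \subset N'$
be the covers corresponding to $\Lambda' = \varphi^{-1}(c\Z)$. Our map lifts
to a map from $M'$ to the $c$-fold cover of the circle, and this restricts to
a diffeomorphism on a lift $f_1$ of~$f_0$. Take the preimage of a generic
point, and let $S$ be its component that meets~$f_1$. Then $S$ is two-sided,
misses the inner boundary, and crosses $f_1$ exactly once. The image $H$ of
$\pi_1(S)$ in $\Lambda'$ is finitely generated and lies in $\ker\varphi$.

We claim that $H$ is geometrically finite. If not, by
Theorem~\ref{thm:kleinian}\eqref{it:tame}, there is a finite index subgroup
$\Lambda_0 \le \Lambda'$ and a surface group $H_0 \le H$, normal
in~$\Lambda_0$, such that $\Lambda_0/H_0 \cong \Z$. The restriction of
$\varphi$ to $\Lambda_0$ is non-zero and vanishes on~$H_0$, so its kernel is
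exactly~$H_0$. Hence $Q \cap \Lambda_0 \le H_0$. As the fibre has negative
Euler characteristic, this is impossible if $Q \cong \Z^2$. If $Q$ is a closed
surface group, then $Q \cap \Lambda_0$ has finite index in~$H_0$. This is also
impossible, since the limit set of $Q$ is a circle, while that of $H_0$ is the
whole sphere. This proves the claim.

By Theorem~\ref{thm:knotgroup}\eqref{it:efficient}, there is a finite cover
$E' \to E$ in which $M'$ is a component of the preimage of~$M$. The surface
$S$ is properly embedded in~$E'$. We co-orient it such that $f_1$ crosses it
positively, and let $\alpha$ be $n_1$ times its dual class.

It remains to check condition~(A). Let $j \ge 2$. If $f_j$ is not in~$M'$, we
use $(\dagger)$ and Lemma~\ref{lem:extend}. So suppose that $f_j \subset M'$.
Since $f$ meets $\gamma$ once, each solid torus of $N' \setminus M'$ has
exactly one elevation of $f$ on its boundary. Hence $f_1$ and $f_j$ are
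isotopic in $N'$ to distinct simple closed geodesics $g_1$ and~$g_j$, and no
non-trivial power of $g_j$ is conjugate in $\Lambda'$ into
$\langle g_1 \rangle$ or into a cusp subgroup. Nor is such a power conjugate
into~$H$, because $\varphi(g_j) \neq 0$. We apply Lemma~\ref{lem:independent}
to $g_j \in \Lambda'$ and these subgroups, and restrict the resulting cover
and class to the preimage of~$M'$. This shows that, in~$M'$, the curve $f_j$
is virtually independent of the collection formed by $S$, $f_1$, and the inner
boundary. Lemma~\ref{lem:extend} completes the proof.
\end{proof}

\section{Ribbon concordances preserve the cabling parameters}
\label{sec:proofs}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Let $G$ be the unimodular extension. By Proposition~\ref{prop:count}, there is
a root count of weight one for $(\G_J,f,p)$. As $p \ge 2$,
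Proposition~\ref{prop:divisible} and Theorem~\ref{thm:data} imply that $f$ is
a fibre. The meridian generates $H_1(G) \cong \Z$, so it is not a $p$-th power
in~$G$. By the list in Section~\ref{sec:jsj}, we have $J = L_{a,b}$ and
$f^{\pm 1} = \mu^{ab}\lambda$ with $a \ge 2$.

Suppose that $L$ is non-trivial. The element $f' = \mu_L^b\lambda_L^a$ is
conjugate to $f^{\pm 1}$ in~$\G_J$, so it is also a $p$-th power in~$G$. By
Proposition~\ref{prop:count} and Lemma~\ref{lem:companion}, there is a root
count of weight $a$ for $(\G_L,f',p)$. The slope $b/a$ is neither integral nor
meridional, so $f'$ is not a fibre in~$E(L)$. Applying
Theorem~\ref{thm:data} and Proposition~\ref{prop:divisible} to~$L$, we
conclude that $p$ divides~$a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Equation~\eqref{eqn:cable}, the element $\mu^{pq}\lambda$ is a $p$-th power
in the group of~$K_{p,q}$. By Lemma~\ref{lem:ribbon}, the corresponding
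element of $\G_J$ is a $p$-th power in a unimodular extension. So
Theorem~\ref{thm:roots} gives $J = L_{a,b}$, where $ab = pq$, and either $L$
is trivial or $p$ divides~$a$.

We determine $a$ and $b$ using the Alexander polynomials
\[
\Delta_J(t) = \Delta_L(t^a)\,\Delta_{T_{a,b}}(t), \qquad
\Delta_{K_{p,q}}(t) = \Delta_K(t^p)\,\Delta_{T_{p,q}}(t).
\]
For $\omega \in S^1$, let $o_{a,b}(\omega)$ be the order of vanishing of
$\Delta_{T_{a,b}}$ at~$\omega$. It is $1$ if $\omega^{ab} = 1$,
$\omega^a \neq 1$, and $\omega^b \neq 1$, and is $0$ otherwise. By the theorem
of Fox and Milnor~\cite{FM}, the product $\Delta_J\Delta_{K_{p,q}}$ is, up to
a unit, of the form $h(t)h(t^{-1})$ with $h \in \Z[t]$. So it vanishes to even
order at every point of~$S^1$. Let $\zeta$ be a primitive $p$-th root of
unity. Both $\Delta_K(t^p)$ and $\Delta_L(t^a)$ are invariant under
$t \mapsto \zeta t$, hence
\begin{equation} \label{eqn:parity}
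o_{a,b}(\omega) + o_{p,q}(\omega) \equiv
o_{a,b}(\zeta\omega) + o_{p,q}(\zeta\omega) \pmod 2
\end{equation}
for every $\omega \in S^1$.

Taking $\omega = 1$ gives $o_{a,b}(\zeta) = 0$. As $\zeta^{ab} = 1$, this
means that $p$ divides $a$ or~$b$. When $L$ is trivial, we can use
$T_{a,b} = T_{b,a} = T_{-a,-b}$ to arrange that $a$ is a positive multiple
of~$p$. So, in all cases, $a = kp$ and $q = kb$ for some $k \ge 1$, and $k$ is
coprime to~$p$.

Suppose that $k > 1$, and let $\omega$ be a primitive $k$-th root of unity.
Since $\omega^a = \omega^q = 1$, the left-hand side of
Equation~\eqref{eqn:parity} is zero. We also have $(\zeta\omega)^a = 1$, so
$o_{a,b}(\zeta\omega) = 0$. On the other hand,
\[
(\zeta\omega)^{pq} = 1, \qquad (\zeta\omega)^p = \omega^p \neq 1, \qquad
(\zeta\omega)^q = \zeta^q \neq 1,
\]
so $o_{p,q}(\zeta\omega) = 1$. This contradicts Equation~\eqref{eqn:parity}.
Hence $k = 1$, and $J = L_{p,q}$.
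\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, we have $J = L_{p,q}$. If $L$ is trivial, then
$J = T_{p,q}$. Otherwise, $J$ is a satellite, and hence not a torus knot. In
neither case is $J$ hyperbolic. By the work of Schubert~\cite{Schubert}, it is
prime, and
\[
g(J) = p\,g(L) + g(T_{p,q}).
\]
This gives the first two statements. The same formula holds for~$K_{p,q}$, and
the injectivity of the concordance map on knot Floer homology~\cite{Zemke}
implies that $g(J) \le g(K_{p,q})$. So $g(L) \le g(K)$, which gives the third.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:main} uses the concordance only through
Lemma~\ref{lem:ribbon} and the Fox--Milnor condition. So the theorem also
holds for a concordance in any integral homology cobordism from $S^3$
to~$S^3$, provided that its exterior is built from $E(J) \times I$ using only
1-handles and 2-handles.
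\end{rem}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{Ribbon concordance of knots is a partial
ordering}, Comm. Amer. Math. Soc. \textbf{2} (2022), 374--379.

\bibitem{AR} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and
compressions of surface homeomorphisms}, arXiv:2603.10884.

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl, and H.~Wilton, \emph{3-manifold
groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem{BH} S.~Bleiler and C.~Hodgson, \emph{Spherical space forms and Dehn
filling}, Topology \textbf{35} (1996), 809--833.

\bibitem{Bowditch} B.~Bowditch, \emph{Geometrical finiteness for hyperbolic
groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem{Budney} R.~Budney, \emph{JSJ-decompositions of knot and link
complements in $S^3$}, Enseign. Math. \textbf{52} (2006), 319--359.

\bibitem{CF} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces
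in cusped hyperbolic 3-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.

\bibitem{DLVW} A.~Daemi, T.~Lidman, D.~S. Vela-Vick, and C.-M.~M. Wong,
\emph{Ribbon homology cobordisms}, Adv. Math. \textbf{408} (2022), 108580.

\bibitem{Dold} A.~Dold, \emph{Lectures on algebraic topology}, Springer, 1972.

\bibitem{FM} R.~Fox and J.~Milnor, \emph{Singularities of 2-spheres in 4-space
and cobordism of knots}, Osaka J. Math. \textbf{3} (1966), 257--267.

\bibitem{GR} M.~Gerstenhaber and O.~Rothaus, \emph{The solution of sets of
equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962),
1531--1533.

\bibitem{Gordon} C.~McA. Gordon, \emph{Ribbon concordance of knots in the
3-sphere}, Math. Ann. \textbf{257} (1981), 157--170.

\bibitem{HW} F.~Haglund and D.~Wise, \emph{A combination theorem for special
cube complexes}, Ann. of Math. \textbf{176} (2012), 1427--1482.

\bibitem{HP} J.~Hom and J.~Park, \emph{Ribbon concordance and cabling},
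arXiv:2608.06625.

\bibitem{JMi} D.~Johnson and J.~Millson, \emph{Deformation spaces associated
to compact hyperbolic manifolds}, Discrete groups in geometry and analysis,
Progr. Math., vol.~67, Birkh\"auser, 1987, pp.~48--106.

\bibitem{JM} A.~Juh\'asz and M.~Marengon, \emph{Concordance maps in knot Floer
homology}, Geom. Topol. \textbf{20} (2016), 3623--3673.

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces
in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012),
1127--1190.

\bibitem{Minasyan} A.~Minasyan, \emph{Virtual retraction properties in
groups}, Int. Math. Res. Not. (2021), arXiv:1810.02654.

\bibitem{MM} A.~Minasyan and L.~Mineh, \emph{Quasiconvexity of virtual joins
and separability of products in relatively hyperbolic groups}, Algebr. Geom.
Topol. \textbf{25} (2025), arXiv:2207.03362.

\bibitem{PW} P.~Przytycki and D.~Wise, \emph{Mixed 3-manifolds are virtually
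special}, J. Amer. Math. Soc. \textbf{31} (2018), 319--347.

\bibitem{Schubert} H.~Schubert, \emph{Knoten und Vollringe}, Acta Math.
\textbf{90} (1953), 131--286.

\bibitem{Simon} J.~Simon, \emph{Roots and centralizers of peripheral elements
in knot groups}, Math. Ann. \textbf{222} (1976), 205--209.

\bibitem{Thurston} W.~Thurston, \emph{The geometry and topology of
three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Wilkes} G.~Wilkes, \emph{Profinite completions, cohomology and JSJ
decompositions of compact 3-manifolds}, New Zealand J. Math. \textbf{48}
(2018), arXiv:1802.09282.

\bibitem{WZ} H.~Wilton and P.~Zalesskii, \emph{Profinite properties of graph
manifolds}, Geom. Dedicata \textbf{147} (2010), 29--45.

\bibitem{Zemke} I.~Zemke, \emph{Knot Floer homology obstructs ribbon
concordance}, Ann. of Math. \textbf{190} (2019), 931--947.

\end{thebibliography}

\end{document}
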